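\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[unicode]{hyperref}
\hypersetup{colorlinks, linkcolor=blue}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
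\newcommand{\sr}{\mathsf r}
\newcommand{\sk}{\mathsf k}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sambarino's question in all large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sambarino asked whether every Borel Anosov subgroup of $\SL(d,\Rb)$ is virtually a free group or a surface group. For $d\geqslant 6$, Dey proved that this holds unless $d\equiv 0,\pm1 \pmod 8$. We show that it fails in all but at most seventeen of the remaining dimensions, which settles the question for every $d\geqslant 88$. The counterexamples are free products of a closed surface group with $\Zb$. A key ingredient is a family of Borel Anosov deformations of reducible Fuchsian representations whose eigenvalues uniformly avoid those of every integer spin Fuchsian representation with the same underlying hyperbolic structure.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
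\tableofcontents

\section{Introduction}

Anosov subgroups, introduced by Labourie \cite{Lab} and developed by Guichard--Wienhard \cite{GW}, extend convex-cocompactness to higher rank. The limit set of such a group is a transverse subset of a flag manifold, and it carries much of the geometry of the group. For instance, Wang--Yao--Zhang \cite{WYZ} recover the projective Anosov property from the action on a flow space built out of the limit set. It is therefore a basic problem to decide which transverse sets are limit sets, and which hyperbolic groups act on them.

Projective Anosov subgroups are plentiful. At the other extreme are the \emph{Borel Anosov} subgroups of $\SL(d,\Rb)$, for which every pair of consecutive eigenvalues is uniformly separated. The classical examples are Schottky groups and the surface groups of Hitchin and Barbot. This led Sambarino to the following question, see \cite[Section~7]{CT}.
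\begin{quote}
\emph{Is every Borel Anosov subgroup of $\SL(d,\Rb)$ virtually a free group or a closed surface group?}
\end{quote}
The answer is yes for $d=3,4$ by Canary--Tsouvalas \cite{CT}, for $d\equiv 2\pmod 4$ by Tsouvalas \cite{Tso}, and for all $d\geqslant 6$ with $d\not\equiv0,\pm1\pmod 8$ by Dey \cite{Dey}. Dey's proof shows that in these dimensions, a transverse circle of full flags cannot be locally enlarged. Evans--Riestenberg \cite{ER} showed that this obstruction disappears when $d\equiv0,\pm1\pmod 8$, by constructing transverse spheres. Their spheres do not come with an Anosov group, and they list these three congruence classes as open.

\subsection{The main theorem}

We show that Dey's congruence condition is sharp for groups as well, outside of the finite set
\[\Ec:=\{7,8,9,\ 15,16,17,\ 31,32,33,\ 39,40,41,\ 55,\ 63,64,65,\ 87\}~.\]

\begin{theoremalpha}\label{thm: A}
Let $d\geqslant 7$ satisfy $d\equiv0,\pm1\pmod 8$ and $d\notin\Ec$. Then $\SL(d,\Rb)$ contains a Borel Anosov subgroup isomorphic to $\pi_1(S)*\Zb$, where $S$ is a closed hyperbolic surface.

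In particular, for $d\geqslant 88$, Sambarino's question has a positive answer if and only if $d\not\equiv0,\pm1\pmod 8$.
\end{theoremalpha}

The group $\pi_1(S)*\Zb$ is not virtually free because it contains $\pi_1(S)$, and it is not virtually a surface group because it has infinitely many ends. The smallest dimensions covered are $23$, $24$ and $25$. We make no claim about the dimensions in $\Ec$, and we do not know whether there are one-ended counterexamples.

\subsection{Limit curves that are not maximally transverse}

We call a Borel Anosov representation \emph{non-maximal} if some full flag is transverse to every flag in its limit set. (This has nothing to do with the Toledo invariant.) By the combination theorem of Dey--Kapovich--Leeb \cite{DKL}, \Cref{thm: A} follows from the next result.

\begin{theoremalpha}\label{thm: B}
Let $d$ be as in \Cref{thm: A}. The fundamental group of every closed orientable surface of genus at least $2$ admits a non-maximal Borel Anosov representation into $\SL(d,\Rb)$.
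\end{theoremalpha}

\subsection{Avoiding the Fuchsian spectrum}

Let $V_n$ denote the irreducible representation of $\PGL(2,\Rb)$ of dimension $2n+1$. Its weights are the integers $j$ with $|j|\leqslant n$. The representations in \Cref{thm: B} are small deformations of Fuchsian representations into sums of the $V_n$ in which every non-trivial summand occurs an even number of times. These multiplicities provide a complex structure, which we use to write down the transverse flag. They also create repeated eigenvalues, and the main difficulty is to separate all of these at once. We do so with the following building blocks. Here $\ell(\gamma)$ is the hyperbolic length of $\gamma$, and $\lambda_1\geqslant\lambda_2\geqslant\cdots$ are the logarithms of the moduli of the eigenvalues.

\begin{theoremalpha}\label{thm: C}
Let $S$ be the orientation cover of a closed non-orientable hyperbolic surface. Let $s\geqslant 1$ be odd, and let $m_1\geqslant\dots\geqslant m_{8s+4}$ be the weights of
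\[V=V_{s+1}\oplus V_s\oplus V_s\oplus V_{s-1}~.\]
For every $\eta>0$ there are a Borel Anosov representation $\tau:\pi_1(S)\to\SL(V)$, a constant $c>0$ and signs $\varsigma_i\in\{\pm1\}$ such that for all $i$ and all $\gamma\in\pi_1(S)$,
\[c\,\ell(\gamma)\leqslant\varsigma_i\big(\lambda_i(\tau(\gamma))-m_i\ell(\gamma)\big)\leqslant\eta\,\ell(\gamma)~.\]
\end{theoremalpha}

The lower bound is what allows us to take direct sums: a second block, chosen much closer to the Fuchsian locus than the first, has no eigenvalue in common with it.

The first order variation of eigenvalues at a Fuchsian representation changes sign from one closed geodesic to another, so it cannot separate them. The separation comes instead from the second order variation. Its sign is controlled by the convexity of length along Weil--Petersson geodesics, due to Wolpert \cite{Wolp}, in the form given by Wolf \cite{Wolf}. We arrange the deformation so that the larger, oscillating first order term preserves cones that the second order term contracts.

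Borel Anosov deformations of reducible Fuchsian representations were constructed with Higgs bundles by Bronstein--Davalo \cite{BD} in $\SL(3,\Rb)$, and Yao--Zhang \cite{YZ} constructed non-Hitchin Borel Anosov surface groups in $\SL(3k,\Rb)$. The use of a matrix with definite real part to certify transversality is close in spirit to the spinor spheres of \cite{ER}.

\subsection{Structure of the paper}

\Cref{sec: prelim} collects background material. In \Cref{sec: second order} we construct deformations of Fuchsian representations and compute them to second order along the geodesic flow. We prove \Cref{thm: C} in \Cref{sec: blocks}, and Theorems \ref{thm: A} and \ref{thm: B} in \Cref{sec: flags}.

\section{Borel Anosov representations of surface groups}\label{sec: prelim}

In this section, we fix notation and record the tools used later.

Let $\mathsf L=\PGL(2,\Rb)=\operatorname{Isom}(\Hb^2)$, with identity component $\mathsf L_0$. Fix a closed non-orientable hyperbolic surface $\Sigma=\widehat\Gamma\backslash\Hb^2$, and set $\Gamma=\widehat\Gamma\cap\mathsf L_0$ and $S=\Gamma\backslash\Hb^2$. Every closed orientable surface of genus at least $2$ arises as such an $S$.

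\subsection{Eigenvalue gaps and direct sums}

By Kassel--Potrie \cite[Corollary~4.6]{KP}, a representation $\rho:\Gamma\to\SL(d,\Rb)$ is Borel Anosov if and only if there is $c>0$ such that
\begin{equation}\label{eq: KP}
\lambda_k(\rho(\gamma))-\lambda_{k+1}(\rho(\gamma))\geqslant c\,\ell(\gamma)\quad\text{for all }\gamma\in\Gamma\text{ and }1\leqslant k<d~.
\end{equation}
In this case $\rho$ is faithful and has a continuous equivariant limit map $\xi=(\xi^k)$ from $\partial\Hb^2$ to the full flag manifold. It sends the attracting fixed point of $\gamma$ to the attracting flag of $\rho(\gamma)$, and its image is the limit set. Two flags $F,F'$ are \emph{transverse} if $F^k\cap F'^{\,d-k}=0$ for all $k$. We use the following combination theorem.

\begin{theorem}[Dey--Kapovich--Leeb \cite{DKL}]\label{thm: DKL}
Let $\Gamma_1,\Gamma_2\subset\SL(d,\Rb)$ be Borel Anosov subgroups such that every limit flag of $\Gamma_1$ is transverse to every limit flag of $\Gamma_2$. Then there are finite index subgroups $\Gamma_i'\subset\Gamma_i$ that generate a Borel Anosov subgroup isomorphic to $\Gamma_1'*\Gamma_2'$.
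\end{theorem}

We say that two representations $\rho_1,\rho_2$ of $\Gamma$ are \emph{interlaced} if for all $i,k$ there are a sign and a constant $c>0$ such that $\pm(\lambda_i(\rho_1(\gamma))-\lambda_k(\rho_2(\gamma)))\geqslant c\,\ell(\gamma)$ for all $\gamma$. The trivial one-dimensional representation counts as Borel Anosov and non-maximal.

\begin{lemma}\label{lem: sums}
If $\rho_1,\rho_2$ are interlaced and Borel Anosov, then $\rho_1\oplus\rho_2$ is Borel Anosov, with limit map $\xi^k=\xi_1^{i(k)}\oplus\xi_2^{k-i(k)}$ for a fixed function $i(k)$. If $\rho_1$ and $\rho_2$ are non-maximal, then so is $\rho_1\oplus\rho_2$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq: KP}. The formula holds at attracting fixed points, and these are dense. If $F_1,F_2$ are transverse to the two limit sets, take $F^{d-k}=F_1^{d_1-i(k)}\oplus F_2^{d_2-k+i(k)}$, where $d_1,d_2$ are the two dimensions and $d=d_1+d_2$.
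\end{proof}

\subsection{Representations of $\PGL(2,\Rb)$}

We realize $V_n$ as the homogeneous polynomials of degree $2n$ in $\sx,\sy$, twisted by $\det^{-n}$. We declare the basis
\[e_j=\frac{\sx^{n+j}\sy^{n-j}}{\sqrt{(n+j)!\,(n-j)!}}~,\qquad j=n,n-1,\dots,-n~,\]
to be orthonormal, and we always order it by decreasing $j$. Then $\partial_\sx,\partial_\sy$ are the transposes of multiplication by $\sx,\sy$. The Lie algebra $\mathfrak{sl}_2$ acts by
\[H=\tfrac12(\sx\partial_\sx-\sy\partial_\sy)~,\qquad J_+=\sx\partial_\sy~,\qquad J_-=\sy\partial_\sx~,\]
so $He_j=je_j$ and $[J_+,J_-]=2H$. Set
\[a_t=\exp(tH)~,\qquad R_\theta=\exp\big(\tfrac\theta2(J_--J_+)\big)~,\qquad \sr=\diag(1,-1)\in\mathsf L~.\]
The $R_\theta$ are orthogonal, and
\[R_\pi e_j=(-1)^{n-j}e_{-j}~,\qquad \sr e_j=(-1)^je_j~,\qquad \sr R_\theta\sr=R_{-\theta}~.\]
The symmetric form $\langle v,w\rangle=v\cdot R_\pi w$ is $\mathsf L$-invariant.

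If $V$ is a direct sum of some $V_n$, we equip it with the sum of these structures. We write $\SO(V)$ and $\mathfrak{so}(V)$ for the symmetries of $\langle\cdot,\cdot\rangle$, and $V(j)$ for the $j$-eigenspace of $H$. A symmetric matrix lies in $\mathfrak{so}(V)$ if and only if it anticommutes with $R_\pi$.

\subsection{Periodic linear systems}

Let $N(t)$ be a continuous $\ell$-periodic matrix. The \emph{monodromy} $B$ of $\dot y=Ny$ is the map $y(0)\mapsto y(\ell)$, and its \emph{exponents} are the logarithms of the moduli of its eigenvalues.

\begin{lemma}\label{lem: dichotomy}
Let $\Omega=\diag(1_k,-1_{n-k})$, $\mu\in\Rb$ and $c>0$. Suppose that $y\cdot\Omega(N(t)-\mu)y\geqslant c|y|^2$ for all $t$ and $y$. Then $B$ has $k$ exponents that are at least $(\mu+c)\ell$, and $n-k$ that are at most $(\mu-c)\ell$. The invariant subspace corresponding to the former lies in $\{y\cdot\Omega y\geqslant0\}$.
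\end{lemma}

\begin{proof}
We may assume that $\mu=0$. Along a non-zero solution, $q=y\cdot\Omega y$ satisfies $\dot q\geqslant2c|y|^2\geqslant2c|q|$. Hence $B$ has no eigenvalue of modulus one, and $q$ is positive definite on the expanding subspace and negative definite on the contracting one. This gives the dimensions, and integrating $\dot q\geqslant2c|q|$ gives the bounds.
\end{proof}

\begin{lemma}\label{lem: riccati}
Let $N=\left(\begin{smallmatrix}n&p\\q&-n\end{smallmatrix}\right)$ with $p,q>0$. There is an $\ell$-periodic solution of
\[\dot x=2n+pe^{-x}-qe^{x}\]
such that $(e^{x(0)/2},e^{-x(0)/2})$ spans the attracting line of $B$, and the top exponent is $\frac12\int_0^\ell(pe^{-x}+qe^x)\,dt$. If $v(t)$ is a positive periodic vector with $Nv-\dot v\leqslant\mu(t)v$ coordinatewise, then the top exponent is at most $\int_0^\ell\mu\,dt$.
\end{lemma}

\begin{proof}
The system preserves the positive quadrant, and $B$ has positive entries. Let $y$ be the solution through the Perron eigenvector, and set $x=\log(y_1/y_2)$. Then $x$ solves the equation, and $\log(y_1y_2)$ has derivative $pe^{-x}+qe^x$. For the last claim, $\exp(\int_0^t\mu)\,v(t)$ is a supersolution, so $Bv(0)\leqslant\exp(\int_0^\ell\mu)\,v(0)$.
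\end{proof}

\section{Deformations to second order}\label{sec: second order}

The goal of this section is to deform the Fuchsian representation on $V$, and to put the deformation in a normal form along the geodesic flow.

Let $M=\Gamma\backslash\mathsf L_0=\mathrm T^1S$, with the flow $\varphi^t(x)=xa_{-t}$. For $x\in\mathsf L_0$, let $x^+\in\partial\Hb^2$ be the endpoint of the geodesic $xa_t$ as $t\to+\infty$.

Let $\Phi:\mathfrak{sl}_2\to\mathfrak{so}(V)$ be an $\mathsf L$-equivariant linear map. Since the bracket $\Lambda^2\mathfrak{sl}_2\to\mathfrak{sl}_2$ is an isomorphism, there is a unique equivariant linear map $\Psi$ with $[\Phi(X),\Phi(Y)]=\Psi([X,Y])$. Set
\[P=\Phi(H)\qquad\text{and}\qquad Q=\Psi(H)=\tfrac12[\Phi(J_+),\Phi(J_-)]~.\]
Both lie in the centralizer $\mathfrak l$ of $H$ in $\mathfrak{so}(V)$, so they preserve each $V(j)$.

\begin{proposition}\label{prop: normal form}
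There are continuous functions $\alpha:M\to\Rb$ and $\beta:M\to(0,\infty)$ with the following property. For all $V$ and $\Phi$ as above and all small $\eps>0$, there are a representation $\rho:\Gamma\to\SO(V)$ and continuous maps $T:\mathsf L_0\to\SO(V)$ and $N:M\to\mathfrak l$ such that:
\begin{enumerate}
\item $T(\gamma x)=\rho(\gamma)T(x)$ for all $\gamma\in\Gamma$, and $T(R_\theta)=R_\theta+O(\eps)$;
\item for all $v\in V$, the vector $y(t)=T(\varphi^tx)^{-1}v$ solves $\dot y=N(\varphi^tx)y$;
\item $N=H+\eps\alpha P+\eps^2\beta Q+O(\eps^3)$.
\end{enumerate}
The estimates are uniform on $M$, and uniform for $\Phi$ in a bounded set.
\end{proposition}

If $\gamma x=xa_{\ell(\gamma)}$, then the monodromy of $N$ along the periodic orbit of $x$ is $T(x)^{-1}\rho(\gamma)T(x)$. So the proposition reduces the study of $\rho(\gamma)$ to one periodic system on each $V(j)$.

\begin{proof}
{\bf Step 1. A path of hyperbolic structures.} The Teichm\"uller space of $\Sigma$ is the fixed locus of an isometric involution of the Teichm\"uller space of $S$. It therefore contains a non-constant Weil--Petersson geodesic through our given structure. Let $\ell_t$ be the length function along it. Wolf's formula \cite[Theorem~1.1]{Wolf} expresses $\ell_0''(\gamma)$, for any closed geodesic $\gamma$, as the sum of a non-negative term and the integral over $\gamma$ of $-2(\Delta-2)^{-1}|q|^2$. Here $q\neq0$ is the holomorphic quadratic differential tangent to the path. This function is positive by the strong maximum principle. Hence there is $c_0>0$ with
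\begin{equation}\label{eq: wolf}
\ell_0''(\gamma)\geqslant c_0\,\ell(\gamma)\quad\text{for all }\gamma\in\Gamma~.
\end{equation}
Represent the path by flat connections $d+\omega_t$ on the flat $\mathsf L$-bundle over $\Sigma$, where $\omega_t=t\omega_1+t^2\omega_2+O(t^3)$ is $\mathfrak{sl}_2$-valued. Then $d\omega_1=0$ and $d\omega_2+\frac12[\omega_1\wedge\omega_1]=0$.

{\bf Step 2. A flat connection.} By the definition of $\Psi$, the $\mathfrak{so}(V)$-valued form $\omega^0=\eps\Phi(\omega_1)+\eps^2\Psi(\omega_2)$ has curvature $O(\eps^3)$. We claim that $H^2(\Sigma,\mathfrak{so}(V))=0$. By Poincar\'e duality, this group is dual to the space of vectors in $\mathfrak{so}(V)^*$ on which $\widehat\Gamma$ acts by the orientation character. Such a vector is fixed by $\Gamma$, which is Zariski dense in $\mathsf L$. So it is fixed by $\widehat\Gamma$, and must vanish.

By Hodge theory, $d$ thus has a bounded right inverse $G$ from $C^{0,1/2}$ two-forms to $C^{1,1/2}$ one-forms. For small $\eps$, the map
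\[\zeta\mapsto-G\big(d\omega^0+\tfrac12[(\omega^0+\zeta)\wedge(\omega^0+\zeta)]\big)\]
is a contraction of a ball of radius $O(\eps^3)$. If $\zeta$ is its fixed point, then $d+\omega^0+\zeta$ is flat. Let $\rho$ be the restriction to $\Gamma$ of its holonomy, based at the point $o\in\Hb^2$ fixed by the $R_\theta$.

Each $x\in\mathsf L_0$ is a frame of the fiber at $xo$. Parallel transport to $o$ turns it into an element $T_0(x)\in\SO(V)$, and $T_0$ satisfies (1). It also satisfies (2), with $N$ replaced by $H+A$, where $A(x)$ is the value of $\omega^0+\zeta$ on the unit vector $x$, written in the frame $x$. By equivariance,
\[A=\eps\Phi(A_1)+\eps^2\Psi(A_2)+O(\eps^3)~,\]
where $A_1,A_2:M\to\mathfrak{sl}_2$ are obtained from $\omega_1,\omega_2$ in the same way.

{\bf Step 3. Block diagonalization.} Write $\mathfrak{so}(V)=\mathfrak l\oplus\mathfrak m$, where $\mathfrak m$ is the sum of the non-zero eigenspaces of $\operatorname{ad}H$. A dot denotes the derivative along the flow. Replacing $T_0$ by $T_0e^Y$ replaces $H+A$ by
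\[e^{-Y}(H+A)e^Y-e^{-Y}(e^Y)^{\displaystyle\cdot}=H+A+W+[A,Y]+\tfrac12[W,Y]+\cdots~,\]
where $W=[H,Y]-\dot Y$ and the omitted terms are cubic. For $m\neq0$, the equation $\dot Y-mY=f$ has a unique continuous solution on $M$ for each continuous $f$, given by integrating $f$ against a decaying exponential. By the implicit function theorem, there is a small $Y:M\to\mathfrak m$, depending smoothly on $A$, for which the expression above lies in $\mathfrak l$. To first order, $Y$ is the solution $Y_1$ of $\dot Y_1-[H,Y_1]=A_{\mathfrak m}$, and so the expression equals
\[H+A_{\mathfrak l}+\tfrac12[A_{\mathfrak m},Y_1]_{\mathfrak l}+O(\|A\|^3)~.\]
Let $Z:M\to\Rb J_+\oplus\Rb J_-$ solve $\dot Z-[H,Z]=(A_1)_{\mathfrak m}$. Since $\Phi$ and $\Psi$ commute with $\operatorname{ad}H$, we have $Y_1=\eps\Phi(Z)+O(\eps^2)$. We obtain (3), with $\alpha,\beta$ defined by
\[\alpha H=(A_1)_{\mathfrak l}\qquad\text{and}\qquad\beta H=(A_2)_{\mathfrak l}+\tfrac12[(A_1)_{\mathfrak m},Z]_{\mathfrak l}~.\]
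These functions do not depend on $V$ or $\Phi$.

{\bf Step 4. Positivity of $\beta$.} Applying Step 3 to $\omega_t$ itself gives $\ell_t(\gamma)=\int_\gamma(1+t\alpha+t^2\beta)+O(t^3)$. By \eqref{eq: wolf}, the average of $\beta$ on every periodic orbit is at least $c_0/2$. Periodic measures are dense among invariant probability measures \cite{Sig}, so the same holds for all of these. Thus for some $t_0$, the function $\bar\beta=\frac1{t_0}\int_0^{t_0}\beta\circ\varphi^t\,dt$ is positive. We have $\bar\beta=\beta+\dot h$ with $h=\frac1{t_0}\int_0^{t_0}(t_0-t)\,\beta\circ\varphi^t\,dt$. The further change of frame by $\exp(-\eps^2hQ)$ replaces $\beta$ by $\bar\beta$, up to an error $O(\eps^3)$ in $N$.
\end{proof}

\section{The building blocks}\label{sec: blocks}

In this section we prove \Cref{thm: C}, and we locate the limit sets of the representations obtained. Fix an odd integer $s\geqslant1$, and write
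\[V=V^1\oplus V^2\oplus V^3\oplus V^4=V_{s+1}\oplus V_s\oplus V_s\oplus V_{s-1}~.\]
When the weight $j$ is understood, $e^p$ denotes the vector $e_j$ of $V^p$, if there is one.

\subsection{The deformation}

Define $K_n:\mathfrak{sl}_2\to\End(V_n\oplus V_{n-1})$ by
\[K_n(H)=\sx\sy+\partial_\sx\partial_\sy~,\qquad K_n(J_+)=\partial_\sy^2-\sx^2~,\qquad K_n(J_-)=\sy^2-\partial_\sx^2~,\]
where the multiplications act on $V_{n-1}$ and the derivatives act on $V_n$. Taking commutators with $H,J_\pm$ and conjugating by $\sr$ shows that $K_n$ is equivariant. The matrix $K_n(H)$ exchanges the two vectors of weight $j$ with coefficient $\sqrt{n^2-j^2}$. It is symmetric and anticommutes with $R_\pi$, so $K_n$ takes values in $\mathfrak{so}(V_n\oplus V_{n-1})$. Writing $K_\pm=K_n(J_\pm)$, a direct computation on monomials gives
\begin{align*}
\tfrac12[K_+,K_-]&=(2n-1)H\ \text{ on }V_n~,&\tfrac12[K_+,K_-]&=-(2n+1)H\ \text{ on }V_{n-1}~,\\
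\tfrac12(J_+K_--J_-K_+)&=(n+1)\sx\sy\ \text{ on }V_{n-1}~,&\tfrac12(K_+J_--K_-J_+)&=-(n-1)\sx\sy\ \text{ on }V_{n-1}~.
\end{align*}

Let $J(X)$ act on $V^2\oplus V^3$ by $(v,w)\mapsto(Xw,Xv)$. For small $\eps>0$, set
\[b=\frac1{\log^2(1/\eps)}~,\qquad\sigma=b^2~,\qquad\Phi=\frac1{s+1}K_{s+1}-\sigma J+\frac bsK_s~,\]
where $K_{s+1}$ acts on $V^1\oplus V^2$ and $K_s$ acts on $V^3\oplus V^4$. Let $\tau_\eps$ be the representation given by \Cref{prop: normal form}.

When $s=1$ we also need a variant. Let $V'=V^1\oplus V^2\oplus V^3$ be the complement of the trivial line $V^4$. Let $\tau'_\eps$ be the representation on $V'$ obtained by keeping $\sigma=\log^{-4}(1/\eps)$ and setting $b=0$.

Put $k_j=\sqrt{1-j^2/(s+1)^2}$ and $k_j'=\sqrt{1-j^2/s^2}$. By the identities above, the matrices $P$ and $Q$ on $V(j)$ are symmetric, and their only non-zero entries, up to symmetry, are
\begin{equation}\label{eq: PQ}
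\begin{gathered}
P_{12}=k_j~,\qquad P_{23}=-\sigma j~,\qquad P_{34}=bk_j'~,\\
Q_{11}=\frac{2s+1}{(s+1)^2}\,j~,\qquad Q_{33}=\Big(\sigma^2+\frac{2s-1}{s^2}\,b^2\Big)j~,\qquad Q_{13}=s\sigma k_j~,\\
Q_{22}=\Big(\sigma^2-\frac{2s+3}{(s+1)^2}\Big)j~,\qquad Q_{44}=-\frac{2s+1}{s^2}\,b^2j~,\qquad Q_{24}=-(s+1)\sigma bk_j'~.
\end{gathered}
\end{equation}
Entries involving a summand that does not have weight $j$ are omitted.

We now describe the flags that will approximate the limit set. A full flag of $V$ is \emph{adapted} if it is equal to its own orthogonal flag for $\langle\cdot,\cdot\rangle$ and refines the filtration by the subspaces $\bigoplus_{i\geqslant j}V(i)$. It is determined by the flags it induces on $V(j)$ for $j>0$, together with an isotropic flag in $V(0)$. Given $C>0$, let $\Kc$ be the compact set of adapted flags with the following two properties.
\begin{enumerate}[label=(K\arabic*)]
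\item\label{K1} For $j>0$, order the basis of $V(j)$ as $e^1,e^3,e^4,e^2$. The flag on $V(j)$ is the image of the coordinate flag under a lower triangular unipotent matrix with entries bounded by $C$.
\item\label{K2} For some $u\geqslant0$ and $v$ with $u^2+v^2=1$, the flag on $V(0)$ begins with $\Span(h_1)\subset\Span(h_1,h_2)$, where
\[h_1=e^1+ve^2+ue^3\qquad\text{and}\qquad h_2=e^4-ue^2+ve^3~.\]
\end{enumerate}
We define a set $\Kc'$ of flags of $V'$ in the same way, using only $h_1$.

\begin{proposition}\label{prop: blocks}
There is $C>0$ such that the following hold for all small $\eps$.
\begin{enumerate}
\item $\tau_\eps$ is Borel Anosov, and $|\lambda_i(\tau_\eps(\gamma))-m_i\ell(\gamma)|\leqslant C\eps\,\ell(\gamma)$.
\item There are $c_\eps>0$ and signs $\varsigma_i$ with $\varsigma_i(\lambda_i(\tau_\eps(\gamma))-m_i\ell(\gamma))\geqslant c_\eps\ell(\gamma)$.
\item The distance from $R_\theta^{-1}\xi(R_\theta^+)$ to $\Kc$ tends to $0$ with $\eps$, uniformly in $\theta$.
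\end{enumerate}
Statements (1) and (3) also hold for $\tau'_\eps$, with $V'$ and $\Kc'$ in place of $V$ and $\Kc$.
\end{proposition}

This implies \Cref{thm: C}. To prove it, fix a point on a periodic orbit of length $\ell$. Let $B_j$ be the monodromy of the restriction of $N-j$ to $V(j)$, which has the form
\[N_j=\eps\alpha P+\eps^2\beta Q+O(\eps^3)~.\]
Below, $o(1)$ refers to $\eps\to0$. All estimates, and the constants $c_\eps>0$, are independent of the periodic point. We use the following pair of lemmas.

\begin{lemma}\label{lem: positive weights}
Let $j>0$. Consecutive exponents of $B_j$ differ by at least $c_\eps\ell$, and the attracting flag of $B_j$ satisfies \ref{K1} for a constant $C$ independent of $\eps$. In the case of $\tau_\eps$, each exponent has absolute value at least $c_\eps\ell$, and the number of positive ones depends only on $j$.
\end{lemma}

\begin{lemma}\label{lem: zero weight}
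Consecutive exponents of $B_0$ differ by at least $c_\eps\ell$, and the attracting flag of $B_0$ is at distance $o(1)$ from a flag as in \ref{K2}.
\end{lemma}

\begin{proof}[Proof of \Cref{prop: blocks}]
Since $N_j=O(\eps)$, the exponents of $B_j$ are $O(\eps)\ell$. This gives the estimate in (1), and the gaps between different weights. As $N$ takes values in $\mathfrak{so}(V)$, the exponents of $B_{-j}$ are the negatives of those of $B_j$. In particular, the middle gap of $B_0$ on the four-dimensional space $V(0)$ bounds its exponents away from $0$. So (1) and (2) follow from the two lemmas and \eqref{eq: KP}.

The map $x\mapsto T(x)^{-1}\xi(x^+)$ is continuous on $M$. At a periodic point its value is the attracting flag of the monodromy, which is adapted and at distance $o(1)$ from $\Kc$. Periodic points are dense and $T(R_\theta)=R_\theta+O(\eps)$, so (3) holds.
\end{proof}

It remains to prove the two lemmas.

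\subsection{The proof of \Cref{lem: positive weights}}

The space $V(j)$ has dimension $1$ if $j=s+1$, dimension $3$ if $j=s$, and dimension $4$ if $0<j<s$.

{\bf Step 1. Separation from zero.} In this step we consider only $\tau_\eps$. Let $\Omega$ be $1$ on $\Span(e^1,e^3)$ and $-1$ on $\Span(e^2,e^4)$. By \eqref{eq: PQ}, the matrix $\Omega P$ is skew-symmetric. The matrix $\Omega Q$ is symmetric, and its smallest eigenvalue is at least a constant multiple of $b^2$, because $Q_{13}=O(b^2)$ and $Q_{24}=O(b^3)$. Since $\eps=o(b^2)$, \Cref{lem: dichotomy} applies with $\mu=0$. Hence the exponents are bounded away from $0$ as required, and the expanding subspace is the graph of a map $\Span(e^1,e^3)\to\Span(e^2,e^4)$ of norm at most $1$.

This settles the case $j=s+1$, where there is nothing to prove for $\tau_\eps'$. When $j<s$, it also gives the middle gap.

{\bf Step 2. The top and bottom exponents.} Let $j\leqslant s$. As $\eps\to0$, the matrix $P$ tends to $k_j$ times the exchange of $e^1$ and $e^2$, and $Q$ tends to a diagonal matrix supported on $\Span(e^1,e^2)$. Choose an orthonormal eigenbasis of $P$ whose first and last vectors are $(e^1\pm e^2)/\sqrt2+o(1)$. Since $\Omega P\Omega=-P$, the spectrum of $P$ is symmetric. So in this basis $P=p\widehat P$, where $p=k_j+o(1)$ and $\widehat P$ is diagonal with first entry $1$, last entry $-1$, and other entries $o(1)$. Up to $o(1)$, the matrix $Q$ is supported on the first and last coordinates, where it equals
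\[\begin{pmatrix}q_0&q\\q&q_0\end{pmatrix}~,\qquad q=\frac{(2s+2)j}{(s+1)^2}~,\qquad q_0=-\frac j{(s+1)^2}~.\]

By \Cref{lem: riccati}, there is a periodic solution of $\dot x=2\eps p\alpha-2\eps^2\beta q\sinh x$. Substitute $y=\exp(x\widehat P/2)z$. Conjugation by $\exp(x\widehat P/2)$ multiplies each matrix entry by at most $e^{|x|}$, and the term of order $\eps$ cancels. We obtain
\[\dot z=\eps^2\beta\big(L+o(\cosh x)\big)z~,\]
where $L$ is supported on the first and last coordinates, and there equals
\[q_0+q\begin{pmatrix}\sinh x&e^{-x}\\e^x&-\sinh x\end{pmatrix}~.\]
The vector $(1,1)$ is an eigenvector of this matrix with eigenvalue $q_0+q\cosh x$. The covector $(1,-1)$ is a left eigenvector with eigenvalue $q_0-q\cosh x$.

Take the sum and the difference of the first and last coordinates of $z$ as new first and last coordinates, and change time by $dt'=\eps^2\beta\cosh x\,dt$. The new period is at least $\eps^2\ell\min\beta$. Up to $o(1)$, the new system is given by a matrix with only three non-zero entries. The first diagonal entry is at least $g:=q-|q_0|>0$, the last is at most $-g$, and the upper right entry is bounded.

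Now multiply the first coordinate by $\delta$ and the last by $1/\delta$, where $\delta\to0$ slowly enough that the error remains $o(1)$. The upper right entry becomes $o(1)$ too. We may then apply \Cref{lem: dichotomy} twice: once with $k=1$ and $\mu=g/2$, and once with $k=\dim V(j)-1$ and $\mu=-g/2$. This gives the first and the last gap.

It also shows that, in the coordinates $z$, the attracting line is spanned by $(1,0,\dots,0,1)+o(1)$ and the attracting hyperplane is the kernel of $(1,0,\dots,0,-1)+o(1)$. In the coordinates $y$, these become
\[(e^{x/2},0,\dots,0,e^{-x/2})+o(e^{|x|/2})\qquad\text{and}\qquad(e^{-x/2},0,\dots,0,-e^{x/2})+o(e^{|x|/2})~.\]
So the attracting line is uniformly transverse to $\Span(e^2,e^3,e^4)$, and the attracting hyperplane is uniformly transverse to $e^2$. By Step 1, when $j<s$ the attracting plane is uniformly transverse to $\Span(e^2,e^4)$. Together these give \ref{K1}. \qed

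\subsection{The proof of \Cref{lem: zero weight}}

On $V(0)$, the vectors $e^1,e^4$ have norm $1$ and $e^2,e^3$ have norm $-1$ for $\langle\cdot,\cdot\rangle$. Identify $V(0)$ with $\Rb^2\otimes\Rb^2$, where $\Rb^2$ has basis $w_+,w_-$, by
\[w_+\otimes w_+=e^1+e^2,\quad w_-\otimes w_-=e^1-e^2,\quad w_+\otimes w_-=e^3+e^4,\quad w_-\otimes w_+=e^3-e^4.\]
Then $\langle\cdot,\cdot\rangle$ is twice the product of the two area forms. So $N_0=N_+\otimes1+1\otimes N_-$ with $N_\pm=\left(\begin{smallmatrix}n_\pm&p_\pm\\q_\pm&-n_\pm\end{smallmatrix}\right)$. By \eqref{eq: PQ},
\[n_\pm=\tfrac12(1\pm b)\eps\alpha+O(\eps^3)~,\qquad p_\pm,q_\pm=\pi_\pm+O(\eps^3)~,\]
where $\pi_\pm:=\frac12\eps^2\beta\sigma\big(s\pm(s+1)b\big)$. In particular $p_\pm,q_\pm>0$.

Let $x_\pm$ and $t_\pm$ be the periodic solutions and top exponents given by \Cref{lem: riccati}. Then $t_\pm\geqslant\int\sqrt{p_\pm q_\pm}\geqslant c_\eps\ell$, and the exponents of $B_0$ are $\pm t_+\pm t_-$. For $\tau'_\eps$ we let $N_0$ act by zero on $e^4$. Then $N_+=N_-$, the exponents on $V'(0)$ are $2t_+,0,-2t_+$, and Steps 1 and 2 below are not needed.

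{\bf Step 1. $t_+-t_-\geqslant c_\eps\ell$.} Let $\nu=(1-b)/(1+b)$, so that $n_-=\nu n_++O(\eps^3)$. Write $x=x_+$ and use the test vector $v=(e^{\nu x/2},e^{-\nu x/2})$. The two coordinates of $N_-v-\dot v$, divided by those of $v$, are
\[\pi_-e^{\mp\nu x}\pm\nu\pi_+\sinh x+O(\eps^3\cosh x)~.\]
Since $\nu\pi_+\sinh|x|\geqslant\pi_-\sinh(\nu|x|)$, \Cref{lem: riccati} gives
\[t_+-t_-\geqslant\int_0^\ell\Big(\pi_+(\cosh x-\nu\sinh|x|)-\pi_-e^{-\nu|x|}-O(\eps^3\cosh x)\Big)dt~.\]
We have $\cosh x-\nu\sinh|x|=\nu e^{-|x|}+(1-\nu)\cosh x$, and $e^{-\nu|x|}\leqslant\nu e^{-|x|}+1-\nu$ by convexity. So the integrand is at least
\[(\pi_+-\pi_-)e^{-\nu|x|}+(1-\nu)\pi_+(\cosh x-1)-O(\eps^3\cosh x)~.\]
The sum of the first two terms is at least a constant multiple of $\eps^2\sigma b\cosh x$, and $\eps=o(\sigma b)$. This proves the claim. The three gaps of $B_0$ are $2t_-$, $2(t_+-t_-)$ and $2t_-$, so they are all at least $c_\eps\ell$.

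{\bf Step 2. $x_+-x_-=o(1)$.} Evaluating the equation for $x_\pm$ at an extremum gives $e^{|x_\pm|}=O(1/(\eps\sigma))$. Hence $(1-\nu)x_+=O(b\log(1/\eps))=o(1)$, and it suffices to show that $f=\nu x_+-x_-$ is $o(1)$.

In $\dot f$, the terms of order $\eps$ cancel. Also, $\nu p_+,\nu q_+,p_-,q_-$ all equal $\pi_+(1+o(1))$, and $\eps^3=o(\pi_+)$. So at an extremum of $f$,
\[\sinh x_+-\sinh x_-=o(\cosh x_++\cosh x_-)~.\]
The quotient of $\sinh x_+-\sinh x_-$ by $\cosh x_++\cosh x_-$ is $\tanh\frac{x_+-x_-}2$. Thus $f=o(1)$ at its extrema, and hence everywhere.

{\bf Step 3. The flag.} Let $w=\cos\psi\,w_++\sin\psi\,w_-$, with $\psi\in[0,\frac\pi2]$, span the attracting line of $N_+$. The attracting line of $B_0$ is at distance $o(1)$ from the span of $w\otimes w$, by Step 2. In the case of $\tau_\eps$, the attracting plane is $w\otimes\Rb^2$, by Step 1. With $u=\sin2\psi$ and $v=\cos2\psi$, we compute that $w\otimes w=h_1$ and $w\otimes(-\sin\psi\,w_++\cos\psi\,w_-)=h_2$. \qed

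\section{Transverse flags}\label{sec: flags}

In this section we prove that the sum of two building blocks is non-maximal, and we deduce Theorems \ref{thm: A} and \ref{thm: B}.

\begin{proposition}\label{prop: pair}
Let $s$ be odd. If $\eps$ is small enough, and $\eps'$ is small enough in terms of $\eps$, then $\tau_\eps\oplus\tau_{\eps'}$ is Borel Anosov and non-maximal. If $s=1$, the same holds for $\tau_\eps\oplus\tau'_{\eps'}$.
\end{proposition}

We first prove the two theorems assuming this proposition.

\begin{proof}[Proof of \Cref{thm: B}]
Write $d=8n+e$ with $e\in\{-1,0,1\}$. Every positive integer other than $1,2,4,5,8$ is a sum of terms from $\{3,7,11\}$. Apart from $7$ and $11$, each of these integers can be written as such a sum with last term $3$. Since $d\notin\Ec$, we may therefore write $n=\sum_{i=1}^k(2s_i+1)$ with every $s_i$ odd, and with $s_k=1$ if $e=-1$.

Choose $\eps_1,\eps_1',\dots,\eps_k,\eps_k'$ in this order, each small enough in terms of the previous ones. Let $\rho_i$ be the representation $\tau_{\eps_i}\oplus\tau_{\eps_i'}$ for $s=s_i$, which has dimension $8(2s_i+1)$. If $e=-1$, use $\tau'_{\eps_k'}$ for the very last summand. If $e=1$, let $\rho_{k+1}$ be the trivial one-dimensional representation.

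By \Cref{prop: blocks}(1) and (2), each summand is interlaced with all the later ones. Each $\rho_i$ is Borel Anosov and non-maximal by \Cref{prop: pair}. By \Cref{lem: sums}, so is their sum, which has dimension $d$.
\end{proof}

\begin{proof}[Proof of \Cref{thm: A}]
Let $\rho$ be given by \Cref{thm: B}. The flags transverse to its limit set form a non-empty open set, which therefore contains a transverse pair. Let $g\in\SL(d,\Rb)$ be a loxodromic element with this pair as its attracting and repelling flags. Applying \Cref{thm: DKL} to $\rho(\Gamma)$ and $\langle g\rangle$ proves the first claim. The second follows from the first and from \cite{Dey}.
\end{proof}

\subsection{A complex flag}

Suppose that a square matrix has non-zero leading principal minors. It then factors uniquely as $n^-Dn^+$, with $D$ diagonal and $n^-,n^+$ lower and upper triangular unipotent. We call the entries of $D$ its \emph{pivots}. On $V_n\otimes\Cb$, define
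\[\sk=\exp(i\pi\sr/4)=\frac{1+i\sr}{\sqrt2}\qquad\text{and}\qquad M_n=\sk^{-1}R_{\pi/2}\,\sk~.\]
Since $\sk$ is unitary and commutes with $R_\pi$, the matrix $M_n$ preserves the Hermitian extension of $\langle\cdot,\cdot\rangle$. Note that $M_0=1$.

\begin{lemma}\label{lem: pivots}
Let $n\geqslant1$. For every $\theta$, the matrix $M_nR_\theta$ has non-zero leading principal minors. Its pivots $D_j(\theta)$, indexed by the weights, have the following properties.
\begin{enumerate}
\item $\re D_j(\theta)>0$ for all $j\neq0$.
\item $D_0(\theta)=e^{i\phi_n(\theta)}$, where $\phi_n$ is continuous and odd, and $\phi_n(0)=\phi_n(\pi)=0$.
\item For $\theta\in(0,\pi)\setminus\{\frac\pi2\}$, we have $0<\phi_n(\theta)<\frac\pi2$. Moreover, $\phi_n(\frac\pi2)$ equals $0$ if $n$ is even and $\frac\pi2$ if $n$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangular elements of $\SL(2,\Rb)$ act on $V_n$ by triangular matrices with positive diagonal entries. For $\theta\in\{0,\pi\}$, the matrix $M_nR_\theta=\sk^{-1}R_{\theta+\pi/2}\sk$ has the same pivots as $R_{\theta+\pi/2}$, and these are positive. Also $\overline{M_n}=\sr M_n\sr$, so the pivots at $\theta$ and at $-\theta$ are complex conjugate. We may thus assume that $\theta\in(-\pi,0)$.

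Define $t\in\Rb$ and $\psi\in(0,\pi)$ by $e^{-2t}=|\tan\frac\theta2|$ and $\tan\frac\psi2=e^{-t}$. In $\SL(2,\Rb)$ we have $R_{\pi/2}a_t=b^-R_\psi$ and $a_{-t}R_\theta=R_{-\psi}b^+$, with $b^-$ lower triangular and $b^+$ upper triangular. As $a_t$ commutes with $\sk$,
\[M_nR_\theta=\sk^{-1}b^-\,\frac{1+iE}{\sqrt2}\,b^+~,\qquad\text{where }E=R_\psi\sr R_{-\psi}=R_{2\psi}\sr~.\]
The matrix $E$ is a real symmetric involution. So $1+iE$ has positive definite Hermitian part, and its leading principal minors are non-zero.

Let $p_j$ be the pivot of $1+iE$ at weight $j$. There is a unique vector $v=e_j+(\text{higher weights})$ with $(1+iE)v=p_je_j+(\text{lower weights})$. Taking the standard Hermitian product with $v$ gives $p_j=|v|^2+i\,\bar v\cdot Ev$. Let $v'$ and $v''$ be the components of $v$ in the eigenspaces of $E$ with eigenvalues $(-1)^j$ and $-(-1)^j$. Then $D_j(\theta)$ is a positive multiple of
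\[|v'|^2-i(-1)^j|v''|^2~.\]

Suppose that $v'$ or $v''$ vanishes. Then $(1+iE)v$ is a multiple of $v$, which forces $v=e_j$ and $R_{2\psi}e_j=\pm e_j$. So $e_j$ is an eigenvector with eigenvalue $j$ of
\[R_{2\psi}HR_{-2\psi}=\cos(2\psi)H+\tfrac12\sin(2\psi)(J_++J_-)~.\]
Since $(J_++J_-)e_j$ is non-zero and orthogonal to $e_j$, we get $\psi=\frac\pi2$ and $j=0$. This means that $\theta=-\frac\pi2$, and in that case $v=e_0$ and $Ee_0=(-1)^ne_0$.

Finally, $M_nR_\theta$ preserves a Hermitian form that pairs the weights $j$ and $-j$. Uniqueness of the triangular factorization gives $|D_0|=1$. All three statements follow.
\end{proof}

For $t\in\Rb$, we have $a_tR_\theta=R_{\theta_t}b^+$, where $b^+$ is upper triangular and $\tan\frac{\theta_t}2=e^{-t}\tan\frac\theta2$. So (1) also holds for $M_na_tR_\theta$, whose middle pivot is $e^{i\phi_n(\theta_t)}$. We set $\phi_0=0$.

\begin{lemma}\label{lem: phases}
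Let $s$ be odd. For $t$ large enough, the angles
\[\phi^+=\phi_{s+1}(\theta_1)~,\qquad\phi=\phi_s(\theta)~,\qquad\phi^-=\phi_{s-1}(\theta_t)\]
satisfy the following for all $\theta$:
\[|\phi|,\ |\phi-\phi^-|\leqslant\tfrac\pi2~,\qquad|\phi^\pm|,\ |\phi-\phi^+|<\tfrac\pi2~,\qquad\cos\phi^->|\sin\phi\,\sin(\phi-\phi^+)|~.\]
\end{lemma}

\begin{proof}
By oddness, we may assume that $\theta\in[0,\pi]$. Then all three angles lie in $[0,\frac\pi2]$, and $\phi^\pm<\frac\pi2$ because $s\pm1$ is even. We have $\phi=\frac\pi2$ only at $\theta=\frac\pi2$, where $\phi^+>0$. This proves all but the last inequality.

The right side of the last inequality is continuous, less than $1$, independent of $t$, and vanishes at $\theta=\pi$. The left side is bounded below by a positive constant independent of $t$. So the inequality holds on a fixed neighborhood of $\pi$. Outside of this neighborhood, $\phi^-\to0$ uniformly as $t\to\infty$.
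\end{proof}

\subsection{The proof of \Cref{prop: pair}}

For $\eps'$ small in terms of $\eps$, the two summands are interlaced by \Cref{prop: blocks}, so their sum is Borel Anosov. Its limit flags are shuffles of the limit flags of the summands, as in \Cref{lem: sums}. The shuffle is ordered by weight. In weight $0$, the two expanding lines of $\tau_\eps$ come first, followed by the expanding lines of the second summand.

Let $\mathbf V$ be the direct sum, and let $d$ be its dimension. By \Cref{prop: blocks}(3) and compactness, it suffices to find one flag that is transverse to $R_\theta f$ for every $\theta$ and every such shuffle $f$ of a flag in $\Kc$ with a flag in $\Kc$ (or $\Kc'$).

We view $\mathbf V$ as $V\oplus iV=V\otimes\Cb$, or as its subspace $V\oplus iV'$. Let $\mathbf M$ act on the complexifications of $V^1,V^2,V^3,V^4$ by
\[M_{s+1}a_1~,\qquad M_s~,\qquad M_s~,\qquad M_{s-1}a_t~,\]
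with $t$ as in \Cref{lem: phases}. If $s=1$, the last of these is the identity, so $\mathbf M$ preserves $V\oplus iV'$. In both cases $\mathbf M$ preserves the symmetric form on $\mathbf V$.

We list $\lfloor d/2\rfloor$ real covectors on $\mathbf V$, by decreasing weight. In each positive weight we take the real and imaginary parts of the coordinates along $e^1,e^3,e^4,e^2$, shuffled in the same way as $f$. In weight $0$, with $z_p$ the coordinate along $e^p$, we take
\[\re(z_1+z_3)~,\qquad\re(z_4-z_2)~,\qquad\im(z_1+z_3)~,\qquad\im(z_4-z_2)~,\]
omitting the last one in the case of $V\oplus iV'$. These covectors span an isotropic subspace of $\mathbf V^*$. For $k\leqslant d/2$, let $F^{d-k}$ be the preimage under $\mathbf M$ of the common kernel of the first $k$ of them, and let $F^k=(F^{d-k})^\perp$. This defines a full flag $F$. Both $F$ and $R_\theta f$ are equal to their orthogonal flags. So it suffices to show, for $k\leqslant d/2$, that the first $k$ covectors are independent on $\mathbf MR_\theta f^k$.

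By \Cref{lem: pivots}, we have $\mathbf MR_\theta=n^-Zn^+$. Here $n^\pm$ are unipotent and raise or lower weights, and $Z$ multiplies each complex line $\Cb e^p$ in each weight by the corresponding pivot. The matrix $n^+$ fixes $f$, and $n^-$ preserves the span of the first $k$ covectors. We are thus reduced to checking, in each weight $j\geqslant0$, that the matrix of our covectors against $Z$ applied to a basis adapted to $f$ has non-zero leading principal minors.

{\bf Case 1. $j>0$.} By \ref{K1}, we may choose the basis so that each vector is some $e^p$ or $ie^p$ plus terms in later summands, for the order $1,3,4,2$. Group the rows and columns of a leading principal submatrix by summand. It becomes block triangular, and each diagonal block is a principal submatrix of multiplication by a pivot $D_j$ on $\Cb=\Rb^2$. Its determinant is $\re D_j$ or $|D_j|^2$. These are positive by \Cref{lem: pivots}(1).

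{\bf Case 2. $j=0$.} Here $Z=\diag(e^{i\phi^+},e^{i\phi},e^{i\phi},e^{i\phi^-})$ in the basis $e^1,e^2,e^3,e^4$. By \ref{K2}, the basis adapted to $f$ is $h_1,h_2,ih_1',ih_2'$, with parameters $(u,v)$ and $(u',v')$, where $u,u'\geqslant0$. The complex covectors $z_1+z_3$ and $z_4-z_2$, evaluated on $Zh_1$ and $Zh_2$, give the matrix
\[m(u,v)=\begin{pmatrix}e^{i\phi^+}+ue^{i\phi}&ve^{i\phi}\\-ve^{i\phi}&e^{i\phi^-}+ue^{i\phi}\end{pmatrix}~.\]
The real matrix to be studied is therefore the map $(\mathbf x,\mathbf y)\mapsto m(u,v)\mathbf x+i\,m(u',v')\mathbf y$ from $\Rb^2\oplus\Rb^2$ to $\Cb^2$, with the real parts listed first. Set $\delta=\phi-\phi^+$ and $\delta'=\phi-\phi^-$. We use \Cref{lem: phases} throughout.

The first two leading minors are
\[\cos\phi^++u\cos\phi\qquad\text{and}\qquad(\cos\phi^++u\cos\phi)(\cos\phi^-+u\cos\phi)+v^2\cos^2\phi~,\]
and both are positive.

For the third, let $(x_1,x_2,y_1)$ lie in the kernel of the leading $3\times3$ submatrix. The first complex coordinate of its image vanishes. After dividing by $e^{i\phi}$, this reads
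\[(\cos\delta+u)x_1+vx_2+\sin\delta\,y_1=0~,\qquad-\sin\delta\,x_1+(\cos\delta+u')y_1=0~.\]
With $\Delta=1+(u+u')\cos\delta+uu'\geqslant1$, we get $x_1=-v(\cos\delta+u')x_2/\Delta$ and $y_1=-v\sin\delta\,x_2/\Delta$. The real part of the second complex coordinate then equals
\[\Big(\cos\phi^-+u\cos\phi+\frac{v^2\cos\phi\,(\cos\delta+u')-vv'\sin\phi\sin\delta}\Delta\Big)x_2~.\]
The factor in parentheses is at least $\cos\phi^--|\sin\phi\sin\delta|>0$. Hence $x_2=0$, and the kernel is trivial.

For the fourth, let $(\mathbf x,\mathbf y)$ lie in the kernel, and put $\mathbf z=\mathbf x+i\mathbf y=(\zeta_1,\zeta_2)$. After dividing by $e^{i\phi}$,
\[\begin{pmatrix}e^{-i\delta}&0\\0&e^{-i\delta'}\end{pmatrix}\mathbf z+\begin{pmatrix}u&v\\-v&u\end{pmatrix}\mathbf x+i\begin{pmatrix}u'&v'\\-v'&u'\end{pmatrix}\mathbf y=0~.\]
Taking the real inner product with $\mathbf z$ gives
\[\cos\delta\,|\zeta_1|^2+\cos\delta'\,|\zeta_2|^2+u|\mathbf x|^2+u'|\mathbf y|^2=0~.\]
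All four terms are non-negative and $\cos\delta>0$, so $\zeta_1=0$ and $ux_2=u'y_2=0$. The first row of the equation now gives $vx_2=v'y_2=0$. Since $u^2+v^2=u'^2+v'^2=1$, we conclude that $\mathbf z=0$. This completes the proof. \qed

\end{document}
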